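\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\sL}{\sqrt L}
\newcommand{\eqdefa}{\overset{\rm def}{=}}
\DeclareMathOperator{\ad}{ad}

\title[Bochner--Riesz means on the Engel group]{Sharp Bochner--Riesz summability\\ on the Engel group and on filiform groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bochner--Riesz means of the sublaplacian on the Engel group, on the model filiform groups of any step, and more generally on stratified groups having an abelian ideal of codimension one. For $1\le p\le 6/5$, and up to $p=4/3$ if the rank is at least three, we show that the critical order on $L^p$ is $d(1/p-1/2)-1/2$, where $d$ is the topological dimension. We also obtain the sharp bound for the maximal operator in the dual range, and a multiplier theorem with the sharp regularity $s>d(1/p-1/2)$.

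The proof rests on a confinement property of one-dimensional anharmonic oscillators, combined with a truncated restriction estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{The Engel group and filiform groups}
A stratified group $G$ is a connected and simply connected Lie group whose Lie algebra splits as a finite sum $\g=\g_1\oplus\g_2\oplus\cdots$ with $[\g_1,\g_j]=\g_{j+1}$. The number of nonzero layers is the step. A basis of $\g_1$, which we declare orthonormal, defines a sublaplacian $\Delta_G$, the sum of the squares of the corresponding left-invariant vector fields. We write $L\eqdefa-\Delta_G$. The rank, the topological dimension and the homogeneous dimension are
$$
r\eqdefa\dim\g_1,\qquad d\eqdefa\dim\g,\qquad Q\eqdefa\sum_j j\dim\g_j .
$$

The model filiform algebra of step $k+1$ has a basis $X,Z_0,\dots,Z_k$ whose only nonzero brackets are $[X,Z_j]=Z_{j+1}$ for $j<k$. Here $r=2$, $d=k+2$ and $Q=1+(k+1)(k+2)/2$. The case $k=1$ is the first Heisenberg group. The case $k=2$ is the Engel group, for which $d=4$ and $Q=7$. Throughout the paper we make the following assumption, which covers these groups and the jet groups $J^k(\R,\R^m)$:
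\begin{equation}\label{A}
\text{$\g$ is not abelian, and has an abelian ideal of codimension one.}
\end{equation}
The sublaplacian is arbitrary.

\subsection{Bochner--Riesz means of the sublaplacian}
For $\delta\ge0$ and $t>0$, the Bochner--Riesz means are
$$
S^\delta_t\eqdefa(1-t^{-2}L)_+^\delta .
$$
Given $1\le p\le2$, the problem is to find the critical order, that is, the infimum of the $\delta$ for which these operators are bounded on $L^p(G)$. We always write
$$
\sigma\eqdefa\frac1p-\frac12 .
$$
Two classical cases show what may be expected.
\begin{enumerate}
\item The Euclidean space $\R^d$. For $p\le2(d+1)/(d+3)$ the critical order is $d\sigma-\frac12$. The upper bound follows from the Stein--Tomas restriction theorem \cite{Tom} by the argument of Fefferman and Stein \cite{Fef}.
\item The Heisenberg groups. For $p=1$, the theorems of M\"uller--Stein \cite{MS} and Hebisch \cite{Heb} give the same order, with $d$ and not $Q$. For $p>1$ the Euclidean argument is not available, since M\"uller \cite{Mu} showed that the restriction theorem fails. This difficulty was overcome only recently by M\"uller, Niedorf, Seeger and Stovall \cite{MNSS}, through square function estimates for the wave operator.
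\end{enumerate}
On other groups of step two, the order $d\sigma-\frac12$ has been reached for $p$ close to $1$ by Niedorf \cite{N1,N3,N4}, who developed a method of Chen and Ouhabaz \cite{CO} based on truncated restriction estimates. The topological dimension does not govern the multiplier problem on every group of step two, see \cite{Thr}.

Much less is known in higher step. The multiplier theorem of Christ \cite{Ch91} and Mauceri--Meda \cite{MM} gives, after interpolation, the sufficient condition $\delta>(Q-1)\sigma$. On the Engel group, Han and Yang \cite{HY} have proved the sharp multiplier theorem at $p=1$, and this gives $\delta>3\sigma$. However $3\sigma$ is strictly larger than $4\sigma-\frac12$ as soon as $p>1$. To our knowledge, the critical order was not known for any $1<p<2$ on any group of step at least three.

Our first result concerns the range $1\le p\le p_*$, where
$$
p_*\eqdefa\frac65\ \text{ if } r=2,\qquad p_*\eqdefa\frac43\ \text{ if } r\ge3 .
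$$

\begin{theorem}\label{t:BR}
Assume \eqref{A}. Let $1\le p\le p_*$, let $q$ be the dual exponent, and let $\delta>d\sigma-\frac12$. Then
$$
\sup_{t>0}\|S_t^\delta f\|_{L^p(G)}\le C\|f\|_{L^p(G)}\qquad\text{and}\qquad
\Big\|\sup_{t>0}|S_t^\delta f|\Big\|_{L^q(G)}\le C\|f\|_{L^q(G)} .
$$
\end{theorem}

The condition on $\delta$ cannot be improved, except possibly at the endpoint.

\begin{theorem}\label{t:nec}
Assume \eqref{A}. If $1\le p\le2$ and $S_1^\delta$ is bounded on $L^p(G)$, then $\delta\ge d\sigma-\frac12$.
\end{theorem}

Thus the critical order on the Engel group is $4/p-5/2$ for $1\le p\le6/5$. At $p=6/5$ it equals $5/6$, while \cite{HY} gives the upper bound $1$.

\subsection{General functions of the sublaplacian}
Fix a nonzero $\eta_0\in C_c^\infty(0,\infty)$, and let $H^s$ denote the $L^2$ Sobolev space on $\R$.

\begin{theorem}\label{t:mult}
Assume \eqref{A}. If $1<p\le p_*$ and $s>d\sigma$, then for every bounded Borel function $F$,
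$$
\|F(\sL)\|_{L^p\to L^p}\le C\sup_{t>0}\|\eta_0F(t\,\cdot)\|_{H^s}.
$$
\end{theorem}

This fails for $s<d\sigma$, by the general lower bound of Martini, M\"uller and Nicolussi Golo \cite{MMN}, or by Theorem~\ref{t:nec}. Interpolating a multiplier theorem at $p=1$ with the spectral theorem can give the same number of derivatives, but only in $L^{1/\sigma}$ instead of $L^2$. The $L^2$ condition is what yields the sharp order of summability.

Both upper bounds come from one estimate. In what follows $R\ge1$ is a power of $2$, and $\cB_R$ is the space of even functions $F\in L^2(\R)$ whose Fourier transform is supported in $[-R,R]$. We fix an even real function $\psi\in C_c^\infty(\R)$, supported in $\frac14\le|\tau|\le4$ and equal to $1$ for $\frac12\le|\tau|\le2$.

\begin{theorem}\label{t:key}
Assume \eqref{A}. For $1\le p\le p_*$, $\e>0$ and $F\in\cB_R$,
$$
\|(\psi F)(\sL)\|_{L^p\to L^p}\le C_\e R^{d\sigma+\e}\|F\|_{L^2(\R)} .
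$$
\end{theorem}

Let us describe the proof. Set $D\eqdefa Q-d$. We split the operator into dyadic pieces on which the frequency in the layer $\g_{j+1}$, $j\ge1$, is at most of order $a^j$, where $R^{-1}\le a\le R^\e$. For each piece we prove two facts, up to factors $R^{C\e}$.
\begin{enumerate}
\item Its kernel lives in a box of volume $R^{d-1}a^{-D-1}$, whereas finite speed of propagation alone gives $R^Q$.
\item Its norm from $L^p$ to $L^2$ is at most of order $a^{D\sigma}(Ra)^{\frac12-\sigma}\|F\|_{L^2}$.
\end{enumerate}
By H\"older's inequality, its norm on $L^p$ is then at most of order $R^{d\sigma}(Ra)^{\frac12-2\sigma}\|F\|_{L^2}$, which is acceptable when $\sigma\ge\frac14$.

This scheme is the one of \cite{CO,N1}. On the Engel group, the same frequency splitting appears in \cite{HY}, together with Agmon estimates for a distant potential well. The new point is that we prove (1) and (2) with no information on individual eigenvalues or eigenfunctions, which is why the step plays no role. In particular, (2) is obtained by interpolating only in the summation over balls of radius $1/a$, keeping the $L^p$ norm on each ball.

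\begin{remark}
The value of $p_*$ is the one given by the method: $6/5$ is the Stein--Tomas exponent of the plane, and $4/3$ corresponds to $\sigma=\frac14$. We do not determine the critical order for $p_*<p<2$, and we do not treat the endpoint $\delta=d\sigma-\frac12$.
\end{remark}

\subsection{Layout}
Section~\ref{s:osc} deals with one-dimensional oscillators and makes no reference to the group. Section~\ref{s:basic} collects the facts about $G$ that we need. Statement (2) is proved in Section~\ref{s:restr}. Statement (1) and Theorem~\ref{t:key} are proved in Section~\ref{s:loc}. In Section~\ref{s:app} we deduce Theorems~\ref{t:BR} and~\ref{t:mult}, and Section~\ref{s:nec} is devoted to Theorem~\ref{t:nec}.

We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on $G$, on the exponents and on fixed cutoffs, but never on $R$, $a$, $h$ or the functions being estimated. We abbreviate $\|\cdot\|_{L^p}$ to $\|\cdot\|_p$, and $\|\cdot\|_{L^p\to L^q}$ to $\|\cdot\|_{p\to q}$.

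\section{Confinement for anharmonic oscillators}\label{s:osc}

Let $P:\R\to\R^m$ be a polynomial of degree at most $k$. Consider the selfadjoint operator
$$
\mathsf H\eqdefa-\frac{d^2}{dx^2}+|P(x)|^2\quad\text{on }L^2(\R),\qquad\text{and set }\ \mathsf E\eqdefa\one_{[0,16]}(\mathsf H).
$$
The potential may have several wells, at arbitrary distances from each other. The next proposition says that a wave of bounded energy needs a very long time to reach a distant well. In this section, constants depend only on $k$, $m$ and the integer $n$.

\begin{proposition}\label{p:conf}
Let $\rho\ge1$ and $M>0$, and assume that $\rho^j|P^{(j)}(0)|\ge M$ for some $j$. If $g=\mathsf Eg$, then for every $t\in\R$ and $n\ge1$,
$$
\|\cos(t\sqrt{\mathsf H})g\|_{L^2(|x|\ge2\rho)}\le\|g\|_{L^2(|x|\ge\rho)}+C_nt^2M^{-n}\|g\|_2 .
$$
\end{proposition}

It is a consequence of the following estimate of Agmon type.

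\begin{lemma}\label{l:agmon}
Under the same assumptions, there are intervals $I_+\subset[\rho,2\rho]$ and $I_-\subset[-2\rho,-\rho]$, of length at least $c\rho$, such that for every $n\ge1$,
$$
\|\one_{I_\pm}\mathsf E\|_{2\to2}+\|\one_{I_\pm}\partial_x\mathsf E\|_{2\to2}\le C_nM^{-n}.
$$
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:conf} from Lemma~\ref{l:agmon}]
Choose a smooth $\kappa:\R\to[0,1]$ which vanishes between $I_-$ and $I_+$, equals $1$ to the left of $I_-$ and to the right of $I_+$, and satisfies $|\kappa'|+|\kappa''|\lesssim1$. The function $v(t)=\kappa\cos(t\sqrt{\mathsf H})g$ solves
$$
(\partial_t^2+\mathsf H)v=-(2\kappa'\partial_x+\kappa'')\,\mathsf E\cos(t\sqrt{\mathsf H})g,\qquad v(0)=\kappa g,\qquad\partial_tv(0)=0 .
$$
The source has norm at most $C_nM^{-n}\|g\|_2$. We conclude by Duhamel's formula, since $\mathsf H^{-1/2}\sin(t\sqrt{\mathsf H})$ has norm at most $|t|$.
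\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:agmon}]
We treat $I_+$, the other case being symmetric. All norms are equivalent on polynomials of degree at most $k$. Applying this to $P(\rho\,\cdot)$, we find that the maximum of $|P|$ on $[\rho,2\rho]$ is $\gtrsim M$, and that $\rho|P'|$ is bounded there by a constant times this maximum. Hence $|P|\gtrsim M$ on an interval $I^0\subset[\rho,2\rho]$ of length $2c\rho$.

Let $I_+$ be the middle half of $I^0$. Let $I^0\supset I^1\supset\dots\supset I^{n+1}=I_+$ be concentric intervals with lengths in arithmetic progression, and put $s_l=\|\one_{I^l}\mathsf E\|_{2\to2}$. Take a real $\kappa\in C_c^\infty(I^l)$, equal to $1$ on $I^{l+1}$, with $|\kappa|+|\kappa'|\lesssim1$. For $v=\mathsf Ev$, an integration by parts gives
\begin{equation}\label{cacc}
\|(\kappa v)'\|_2^2+\big\||P|\kappa v\big\|_2^2=\operatorname{Re}(\mathsf Hv,\kappa^2v)+\|\kappa'v\|_2^2 .
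\end{equation}
Since $\mathsf Hv=\mathsf E\mathsf Hv$ and $\|\mathsf Hv\|_2\le16\|v\|_2$, the right-hand side is $\lesssim s_l^2\|v\|_2^2$. Therefore
$$
Ms_{l+1}+\|\one_{I^{l+1}}\partial_x\mathsf E\|_{2\to2}\lesssim s_l .
$$
As $s_0\le1$, we get $s_{n+1}\le s_n\lesssim M^{-n}$, and the lemma follows.
\end{proof}

\section{Basic facts on the group}\label{s:basic}

\subsection{Coordinates}
Let $\mathfrak a$ be the ideal in \eqref{A}. It contains $[\g,\g]$, so $\mathfrak a\cap\g_1$ is a hyperplane of $\g_1$. Let $X\in\g_1$ be a unit normal to it, and let $N$ be the restriction of $\ad X$ to $\mathfrak a$. Choose an orthonormal basis $Y_1,\dots,Y_m$ of $\mathfrak a\cap\g_1$ adapted to the flag $(\ker N^j\cap\g_1)_j$, so that $r=m+1$. Let $k_i$ be the largest $j$ with $N^jY_i\neq0$, and let $k=\max k_i$. The vectors $N^jY_i$, $0\le j\le k_i$, form a basis of $\mathfrak a$.

We identify $(x,y)\in\R\times\R^{d-1}$ with $\exp(\sum y_{ij}N^jY_i)\exp(xX)$. Lebesgue measure is then a bi-invariant Haar measure, and
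\begin{equation}\label{law}
(x,y)\cdot(\tilde x,\tilde y)=(x+\tilde x,\ y+e^{xN}\tilde y),\qquad X=\partial_x,\qquad Y_i=\sum_{j=0}^{k_i}\frac{x^j}{j!}\,\partial_{y_{ij}} .
\end{equation}
We have $L=-X^2-\sum Y_i^2$, and we set $\nabla_G=(X,Y_1,\dots,Y_m)$. We split $y=(y^0,y')$, with $y^0=(y_{i0})\in\R^m$ and $y'=(y_{ij})_{j\ge1}\in\R^{d-r}$. Note that $D=Q-d$ is the sum of $j$ over all pairs $(i,j)$.

We denote by $|z|$ the Carnot--Carath\'eodory distance from $z=(x,y)$ to the identity. It is comparable to $|x|+\sum|y_{ij}|^{1/(j+1)}$. Convolution is $f\star g(z)=\int f(w)g(w^{-1}z)\,dw$, and the kernel of a left-invariant operator $T$ is the distribution $K$ such that $Tf=f\star K$. We refer to \cite{FS} for maximal functions and Calder\'on--Zygmund theory on $G$.

\subsection{Functional calculus}
The Fourier transform in $y$, written $f\mapsto\widehat f(x,\xi)$, turns $L$ into the direct integral of the operators
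$$
\mathsf H_\xi\eqdefa-\frac{d^2}{dx^2}+|P_\xi(x)|^2,\qquad P_{\xi,i}(x)\eqdefa\sum_{j=0}^{k_i}\xi_{ij}\frac{x^j}{j!}\,.
$$
On the Engel group these are the quartic oscillators studied in \cite{BBGL}. We shall use three classical facts.
\begin{itemize}
\item If $\Phi$ is an even Schwartz function, the kernel $k_\Phi$ of $\Phi(\sL)$ is a Schwartz function \cite{Hul}.
\item The kernel of $\cos(t\sL)$ is supported in $\{|z|\le|t|\}$, see \cite{Mel}.
\item The kernel of $W(\sL)$ satisfies $\|k_W\|_2^2=c\int_0^\infty|W(\tau)|^2\tau^{Q-1}d\tau$, see \cite{Ch91}. For the Engel group, the constant is computed in \cite{BBGL}.
\end{itemize}
By interpolation, the last identity implies that for $W$ supported in $[0,\Lambda]$ and $1\le p\le2$,
\begin{equation}\label{crude}
\|W(\sL)\|_{p\to2}\lesssim\|W\|_\infty^{1-2\sigma}\big(\Lambda^{Q-1}\|W\|_2^2\big)^\sigma\le\Lambda^{Q\sigma}\|W\|_\infty .
\end{equation}
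If $F\in\cB_R$, then
\begin{equation}\label{wave}
F(\sL)=\frac1{2\pi}\int_{-R}^R\widehat F(t)\cos(t\sL)\,dt,\qquad\|\widehat F\|_1\lesssim R^{\frac12}\|F\|_2 .
\end{equation}
Splitting $g$ into dyadic annuli and using the finite speed of propagation, we deduce that for all $n\ge0$,
\begin{equation}\label{moment}
\|(1+|z|)^nF(\sL)g\|_2\lesssim R^{n+\frac12}\|F\|_2\,\|(1+|z|)^ng\|_2 .
\end{equation}

Following Cowling and Sikora \cite{CS}, we put
$$
\|W\|_{R,2}\eqdefa\Big(\frac1R\sum_{l\in\Z}\ \sup_{[l/R,(l+1)/R)}|W|^2\Big)^{\frac12}.
$$
Clearly $\|W\|_2\le\|W\|_{R,2}$ and $\|W\|_\infty\le R^{1/2}\|W\|_{R,2}$. For $F\in\cB_R$ we have $\|F'\|_2\le R\|F\|_2$, so the Sobolev inequality on each interval gives
\begin{equation}\label{PP}
\|F\|_{R,2}\lesssim\|F\|_2 .
\end{equation}

\subsection{Frequency cutoffs}
For $\omega\in\mathcal S(\R^{d-r})$ and $a>0$, let $\omega[a]$ be the operator which multiplies $\widehat f(x,\xi)$ by
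$$
\omega\Big(\big(a^{-j}P_{\xi,i}^{(j)}(x)\big)_{j\ge1}\Big).
$$
By \eqref{law}, it is left-invariant, and its kernel is the measure on the subgroup $\{x=0,\ y^0=0\}$ with density $a^D\check\omega((a^jy_{ij}))$. Here $\check\omega$ is the inverse Fourier transform. In particular $\|\omega[a]\|_{p\to p}\le\|\check\omega\|_1$. These operators commute with each other, though not with $L$.

Fix a real $\chi\in C_c^\infty((-2,2)^{d-r})$ equal to $1$ on $[-1,1]^{d-r}$. Set $\varpi(\zeta)=\chi(\zeta)-\chi((2^j\zeta_{ij}))$, and for $a\in2^\Z$,
$$
\Theta_a\eqdefa\chi[a],\qquad\Pi_a\eqdefa\varpi[a]=\Theta_a-\Theta_{a/2}.
$$
On the support of $\varpi$, at least one coordinate satisfies $|\zeta_{ij}|\ge2^{-j}$. Moreover $\Theta_{2a}\Theta_a=\Theta_a$ and $\Theta_{2a}\Pi_a=\Pi_a$. Once $R$ is fixed, we only use $a\ge1/R$, and we agree that \emph{$\Pi_{1/R}$ stands for $\Theta_{1/R}$}. With this convention,
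\begin{equation}\label{part}
\sum_{1/R\le a\le b}\Pi_a=\Theta_b .
\end{equation}

\section{A truncated restriction estimate}\label{s:restr}

In this section $1\le p\le2(r+1)/(r+3)$, a range which contains $[1,p_*]$. Our goal is the following statement.

\begin{proposition}\label{p:restr}
If $a\ge1/R$ and $W$ is a bounded Borel function supported in $[\frac14,4]$, then
$$
\|W(\sL)\Pi_a\|_{p\to2}\lesssim a^{D\sigma}(Ra)^{\frac12-\sigma}\|W\|_{R,2}.
$$
\end{proposition}

\subsection{Spectral clusters of width $a$}
We rely on a local estimate for magnetic Laplacians.

\begin{theorem}[Koch--Tataru \cite{KT}]\label{t:KT}
Let $q_r=2(r+1)/(r-1)$ and $\mathsf M=\sum_{l=1}^r(-ih\partial_l+A_l)^2$. Let $0<h\le1$, let $A$ range in a bounded subset of $C^\infty(\R^r;\R^r)$, and let $E$ range in a compact subset of $(0,\infty)$. Then, uniformly in these parameters and for all smooth $v$,
$$
\|v\|_{L^{q_r}(B(0,1))}\lesssim h^{-1/q_r}\big(\|v\|_{L^2(B(0,2))}+h^{-1}\|(\mathsf M-E)v\|_{L^2(B(0,2))}\big).
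$$
\end{theorem}

This is Theorem~2(a) in the arXiv version of \cite{KT}, applied to the real symbol $h^{-1}(|h\xi+A|^2-E)$, whose zero sets in $\xi$ are spheres. Frequencies much larger than $1/h$ are handled by ellipticity. It is used in this form in \cite[Lemma~2]{KR} for a constant magnetic field.

\begin{lemma}\label{l:cluster}
For $0<a\le1$ and $\frac18\le\lambda\le8$, we have
$\|\one_{[\lambda,\lambda+a]}(\sL)\Theta_a\|_{p\to2}\lesssim a^{\frac12+D\sigma}$.
\end{lemma}

\begin{proof}
Let $q=p'$, so that $q\ge q_r$. By duality, we must bound $\|\Theta_au\|_q$ when $u=\one_{[\lambda,\lambda+a]}(\sL)u$.

Let $u_\eta(x,y^0)$ be the Fourier transform of $u$ in $y'$ only. It turns $L$ into the operator
$$
\mathsf M_\eta=-\partial_x^2+\sum_{i=1}^m\Big(-i\partial_{y_{i0}}+\sum_{j\ge1}\eta_{ij}\frac{x^j}{j!}\Big)^2\quad\text{on }\R^r .
$$
The symbol of $\Theta_a$ depends only on $(x,\eta)$. By Taylor's formula, for $|x|\le1/a$ it vanishes unless $\eta$ lies in
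$$
V_a\eqdefa\{|\eta_{ij}|\le6a^j\},\qquad|V_a|\lesssim a^D .
$$
Put $\Sigma_l=\{|x|\le l/a\}\times\R^m$. The inequalities of Hausdorff--Young and H\"older in $\eta$, followed by Minkowski's inequality, give
\begin{equation}\label{HY}
\|\Theta_au\|_{L^q(|x|\le1/a)}\lesssim a^{D\sigma}\Big(\int_{V_a}\|u_\eta\|_{L^q(\Sigma_1)}^2\,d\eta\Big)^{\frac12}.
\end{equation}

Let $\eta\in V_a$. After rescaling $\R^r$ by the factor $a$, the operator $\mathsf M_\eta$ has the form of Theorem~\ref{t:KT}, with $h=a$ and with $A$ a polynomial in $x$ with bounded coefficients. We apply that theorem on balls of radius $1/a$ covering $\Sigma_2$, and sum using $\ell^2\subset\ell^{q_r}$. Since $\frac r2-\frac{r+1}{q_r}=\frac12$, we obtain
$$
\|v\|_{L^{q_r}(\Sigma_2)}\lesssim a^{\frac12}\big(\|v\|_{L^2(\Sigma_4)}+a^{-1}\|(\mathsf M_\eta-\lambda^2)v\|_{L^2(\Sigma_4)}\big).
$$
The coefficients of $\mathsf M_\eta$ and their derivatives are uniformly bounded on $\Sigma_2$. Interior elliptic regularity on unit balls therefore gives
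$$
\|v\|_{L^q(\Sigma_1)}\lesssim\sum_{n=0}^r\|\mathsf M_\eta^nv\|_{L^{q_r}(\Sigma_2)}.
$$
Inserting these two bounds in \eqref{HY} and using Plancherel's theorem, we find
$$
\|\Theta_au\|_{L^q(|x|\le1/a)}\lesssim a^{\frac12+D\sigma}\sum_{n=0}^r\Big(\|L^nu\|_{L^2(|x|\le4/a)}+a^{-1}\|(L-\lambda^2)L^nu\|_{L^2(|x|\le4/a)}\Big).
$$
By left invariance, the same holds with $x$ replaced by $x-l/a$, for all $l\in\Z$. We sum over $l$ using $\ell^2\subset\ell^q$. It remains to note that $\|L^nu\|_2\lesssim\|u\|_2$ and $\|(L-\lambda^2)L^nu\|_2\lesssim a\|u\|_2$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:restr}}
For $a\ge1$, the result follows from \eqref{crude}, which gives the bound $R^{1/2-\sigma}\|W\|_{R,2}$. Assume from now on that $a<1$. All functions $f$ below belong to $L^1\cap L^2$.

\smallskip
\emph{Step 1: a cutoff with compactly supported kernel.}
Choose $\omega$ with $\check\omega\in C_c^\infty$, such that $\omega$ does not vanish on $[-2,2]^{d-r}$, and put $\Omega_a=\omega[a]$. Its kernel is supported in $\{|z|\le C/a\}$. Since $\Pi_a$ is the product of $\Omega_a$ and of $(\varpi/\omega)[a]$, or of $(\chi/\omega)[a]$ if $a=1/R$, it is enough to estimate $W(\sL)\Omega_a$.

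We write, with $b$ dyadic,
$$
\Omega_a=\Theta_{2a}\Theta_a\Omega_a+\sum_{b>a}\Theta_{2b}\Pi_b\Omega_a .
$$
The symbol of $\Pi_b\Omega_a$ at scale $b$ is $\varpi(\zeta)\,\omega(((b/a)^j\zeta_{ij}))$, so $\|\Pi_b\Omega_a\|_{p\to p}\lesssim(a/b)^n$ for every $n$. We apply Lemma~\ref{l:cluster} at scale $2b$ when $2b\le1$, and \eqref{crude} otherwise. This shows that Lemma~\ref{l:cluster} holds with $\Omega_a$ in place of $\Theta_a$.

Let $\mu_f$ be the spectral measure of $\sL$ for the vector $\Omega_af$. We have just seen that
$$
\mu_f([\lambda,\lambda+a])\lesssim a^{1+2D\sigma}\|f\|_p^2\qquad\text{for }\tfrac18\le\lambda\le8,
$$
and \eqref{crude} gives $\mu_f([0,\Lambda])\lesssim\Lambda^{2Q\sigma}\|f\|_p^2$. Consequently, for each fixed Schwartz function $\Phi$,
\begin{equation}\label{smooth}
\int_0^\infty\Big|\Phi\Big(\frac{\tau-\lambda}a\Big)\Big|\,d\mu_f(\tau)\lesssim a^{1+2D\sigma}\|f\|_p^2\qquad\text{for }\tfrac14\le|\lambda|\le4 .
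\end{equation}
Indeed, the first bound handles $\tau\in[\frac18,8]$. For the other $\tau\ge0$, the integrand is $O(a^n(1+\tau)^{-n})$ for every $n$.

\smallskip
\emph{Step 2: one ball.}
Assume that $f$ is supported in a ball of radius $1/a$. Then $\Omega_af$ is supported in a ball of radius $C/a$. By finite speed of propagation, $\int\cos(t\tau)\,d\mu_f(\tau)=0$ for $|t|>2C/a$.

Let $\Phi$ be a Schwartz function with $\widehat\Phi=1$ on $[-2C,2C]$. The even part of $\mu_f$ is then equal to its convolution with $a^{-1}\Phi(\cdot/a)$. By \eqref{smooth}, $\mu_f$ has a density $\lesssim a^{2D\sigma}\|f\|_p^2$ on $[\frac14,4]$. Hence
\begin{equation}\label{oneball}
\|W(\sL)\Omega_af\|_2\lesssim a^{D\sigma}\|W\|_{R,2}\|f\|_p .
\end{equation}

\smallskip
\emph{Step 3: square summation over balls.}
Partition $G$ into sets $U_\nu$ contained in balls of radius $1/a$ whose centers are $1/a$-separated. For a general $f$, put $f_\nu=\one_{U_\nu}f$.

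Cover $[\frac14,4]$ by consecutive intervals $J_l=[\lambda_l,\lambda_l+a)$ with $\lambda_l\in[\frac14,4]$. Since $a\ge1/R$,
$$
\sum_l\sup_{J_l}|W|^2\lesssim R\|W\|_{R,2}^2 .
$$
Choose now an even Schwartz function $\Phi\ge0$, with $\Phi\ge1$ on $[0,1]$ and $\widehat\Phi$ supported in $[-1,1]$. Set
$$
\Phi_l(\tau)=\Phi\Big(\frac{\tau-\lambda_l}a\Big)+\Phi\Big(\frac{\tau+\lambda_l}a\Big).
$$
The operator $\Phi_l(\sL)$ is nonnegative, and its kernel is supported in $\{|z|\le1/a\}$. For each $\nu$, the product $(\Phi_l(\sL)\Omega_af_\nu,\Omega_af_{\nu'})$ is therefore nonzero only for a bounded number of $\nu'$. The Cauchy--Schwarz inequality and \eqref{smooth} yield
$$
\mu_f(J_l)\le\int\Phi_l\,d\mu_f\lesssim\sum_\nu\int\Phi_l\,d\mu_{f_\nu}\lesssim a^{1+2D\sigma}\sum_\nu\|f_\nu\|_p^2 .
$$
Multiplying by $\sup_{J_l}|W|^2$ and summing over $l$, we get
\begin{equation}\label{manyballs}
\|W(\sL)\Omega_af\|_2\lesssim a^{D\sigma}(Ra)^{\frac12}\|W\|_{R,2}\Big(\sum_\nu\|f_\nu\|_p^2\Big)^{\frac12}.
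\end{equation}

\smallskip
\emph{Step 4: interpolation.}
Fix $f$, discard the $f_\nu$ which vanish, and consider the linear map
$$
(c_\nu)\longmapsto W(\sL)\Omega_a\sum_\nu c_\nu\frac{f_\nu}{\|f_\nu\|_p}\,.
$$
By \eqref{oneball}, its norm from $\ell^1$ to $L^2$ is $\lesssim a^{D\sigma}\|W\|_{R,2}$. By \eqref{manyballs}, its norm from $\ell^2$ to $L^2$ obeys the same bound with an extra factor $(Ra)^{1/2}$. By the Riesz--Thorin theorem, the extra factor on $\ell^p$ is $(Ra)^{1-1/p}=(Ra)^{1/2-\sigma}$. Taking $c_\nu=\|f_\nu\|_p$ completes the proof. \qed

\section{Localization of the kernels: proof of Theorem~\ref{t:key}}\label{s:loc}

Fix $0<\e<1$. For dyadic $a$ with $R^{-1}\le a\le R^\e$, define
$$
\rho\eqdefa\frac{R^{2\e}}a\ge R^\e,\qquad B_a\eqdefa\big\{|x|\le3\rho,\ \ |y_{ij}|\le13R\rho^j\ \text{ for all }i,j\big\}.
$$
By \eqref{law}, the product set $B_a\cdot B_a$ lies in a box of the same shape with larger constants. Thus
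\begin{equation}\label{vol}
|B_a\cdot B_a|\lesssim|B_a|\lesssim R^{d-1}\rho^{D+1}.
\end{equation}
We call a quantity \emph{negligible} if it is $O(R^{-n})$ for every $n$, uniformly in $a$ and in the time $|t|\le R$.

\subsection{The kernels live in $B_a$}

\begin{proposition}\label{p:loc}
Let $F\in\cB_R$ with $\|F\|_2\le1$, and let $K_a$ be the kernel of $(\psi F)(\sL)\Pi_a$. Then the norms of $K_a$ in $L^1(G\setminus B_a)$ and in $L^2(G\setminus B_a)$ are negligible.
\end{proposition}

\begin{proof}
We have $K_a=F(\sL)g$, where $g$ is the kernel of $\psi(\sL)\Pi_a$. Explicitly,
\begin{equation}\label{defg}
g(x,y)=\int_{\R^{d-r}}a^D\check\varpi((a^jw_{ij}))\,k_\psi(x,y^0,y'-w)\,dw,
\end{equation}
with $\chi$ in place of $\varpi$ if $a=1/R$. The fields $X$ and $Y_i$ commute with translations in $y$. Moreover $k_\psi$ and $\check\varpi$ are Schwartz functions, $\rho\ge R^\e$ and $\rho a\ge1$. It follows that:
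\begin{itemize}
\item $\|g\|_2+\|Lg\|_2\lesssim1$, and $\|(1+|z|)^ng\|_2\lesssim R^n$ for all $n$;
\item $g$ and $\nabla_Gg$ have negligible $L^2$ norms on $\{|x|\ge\rho\}$ and on each set $\{|y_{ij}|\ge R\rho^j\}$.
\end{itemize}
Put $u(t)=\cos(t\sL)g$. We shall show that $\|u(t)\|_{L^2(G\setminus B_a)}$ is negligible. Since $u$ is even in time, we may assume that $0\le t\le R$.

\smallskip
\emph{Step 1: the variable $x$.}
We claim that $\|u(t)\|_{L^2(|x|\ge2\rho)}$ is negligible. If $a=1/R$, then $\rho\ge R$, and the claim follows from the finite speed of propagation.

If $a>1/R$, then \eqref{defg} gives $\widehat g(x,\xi)=\varpi((a^{-j}\xi_{ij}))\,\widehat{k_\psi}(x,\xi)$. For almost every $\xi$, the function $\widehat g(\cdot,\xi)$ therefore lies in the range of $\one_{[0,16]}(\mathsf H_\xi)$. It vanishes unless $|\xi_{ij}|\ge(a/2)^j$ for some $i$ and some $j\ge1$, and in that case
$$
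\rho^j|P_\xi^{(j)}(0)|\ge(\rho a/2)^j\ge2^{-k}R^{2\e}.
$$
We apply Proposition~\ref{p:conf} with $M=2^{-k}R^{2\e}$ and take the $L^2$ norm in $\xi$. This proves the claim.

Next we use \eqref{cacc} for $\mathsf H_\xi$, with a cutoff supported in $\{|x|\ge2\rho\}$, and integrate in $\xi$. Since $\|Lu(t)\|_2\lesssim1$, we find that $\|Xu(t)\|_{L^2(3\rho\le|x|\le4\rho)}$ is negligible as well.

\smallskip
\emph{Step 2: the variables $y_{ij}$.}
Let $\kappa\in C_c^\infty(-4,4)$ be equal to $1$ on $[-3,3]$, and put $v=\kappa(x/\rho)u$. By Step 1, the source
$$
e\eqdefa(\partial_t^2+L)v=-2\rho^{-1}\kappa'(x/\rho)Xu-\rho^{-2}\kappa''(x/\rho)u
$$
has negligible $L^2$ norm. Let $\varphi=\pm y_{ij}/\rho^j$. On the support of $v$ we have
$$
|\nabla_G\varphi|=\frac{|x|^j}{j!\,\rho^j}\le\frac{4^j}{j!}\le11 .
$$
Let $\beta$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,R]$ and to $1$ on $[2R,\infty)$. Define
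$$
\mathcal E(t)=\int_G\beta(\varphi-11t)\big(|\partial_tv|^2+|\nabla_Gv|^2\big)\,dz .
$$
An integration by parts gives
\begin{align*}
\mathcal E'(t)={}&-\int_G\beta'(\varphi-11t)\Big(11\big(|\partial_tv|^2+|\nabla_Gv|^2\big)+2\operatorname{Re}\big(\overline{\partial_tv}\,\nabla_G\varphi\cdot\nabla_Gv\big)\Big)dz\\
&+2\operatorname{Re}\int_G\beta(\varphi-11t)\,e\,\overline{\partial_tv}\,dz .
\end{align*}
The first term is nonpositive, so $\mathcal E'\le2\|e\|_2\,\mathcal E^{1/2}$. As $\mathcal E(0)$ is negligible, so is $\mathcal E(t)$. Hence $\partial_tv$ is negligible in $L^2(\varphi\ge13R)$. After integration in time, the same is true of $v$. Since $u=v$ for $|x|\le3\rho$, Steps 1 and 2 together show that $\|u(t)\|_{L^2(G\setminus B_a)}$ is negligible.

\smallskip
\emph{Step 3: conclusion.}
By \eqref{wave}, $\|K_a\|_{L^2(G\setminus B_a)}$ is negligible. Since $(1+|z|)^{-Q}\in L^2(G)$,
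$$
\|K_a\|_{L^1(G\setminus B_a)}\lesssim\|(1+|z|)^QK_a\|_{L^2(G\setminus B_a)}\le\|K_a\|_{L^2(G\setminus B_a)}^{\frac12}\|(1+|z|)^{2Q}K_a\|_2^{\frac12}.
$$
The last factor is bounded by a fixed power of $R$, thanks to \eqref{moment}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:key}}
We use the following form of the localization argument of \cite{Fef}.

\begin{lemma}\label{l:FS}
Let $1\le p\le2$. If $T$ is a left-invariant operator whose kernel is supported in $B_a$, then $\|T\|_{p\to p}\lesssim|B_a|^\sigma\|T\|_{p\to2}$. The same holds if $T$ maps Hilbert space valued functions to scalar functions.
\end{lemma}

\begin{proof}
Write $B=B_a$ and $B^2=B\cdot B$. We have $Tf=|B|^{-1}\int_Gh_w\,dw$, where $h_w=T(\one_{wB}f)$ is supported in $wB^2$. For a given $z$, the set of $w$ such that $z\in wB^2$ has measure $|B^2|$. H\"older's inequality, first in $w$ and then in $z$, gives
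$$
\|Tf\|_p^p\le\frac{|B^2|^{p-1}}{|B|^p}\int_G\|h_w\|_p^p\,dw\le\frac{|B^2|^{p-1}}{|B|^p}\,|B^2|^{p\sigma}\|T\|_{p\to2}^p\int_G\|\one_{wB}f\|_p^p\,dw .
$$
The last integral equals $|B|\,\|f\|_p^p$, and we conclude by \eqref{vol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Assume that $\|F\|_2=1$, and let $b$ be the largest power of $2$ not exceeding $R^\e$. By \eqref{part},
\begin{equation}\label{split}
(\psi F)(\sL)=\sum_{1/R\le a\le b}(\psi F)(\sL)\Pi_a+(\psi F)(\sL)(1-\Theta_b).
\end{equation}
The kernel of the last term is $F(\sL)g$, where $\widehat g=\big(1-\chi((b^{-j}\xi_{ij}))\big)\widehat{k_\psi}$. Every Schwartz seminorm of $g$ is negligible. By \eqref{moment} with $n=Q$, this kernel is negligible in $L^1$.

Consider now the term of index $a$. By Proposition~\ref{p:loc} and Young's inequality, replacing its kernel $K_a$ by $\one_{B_a}K_a$ changes its norms $L^p\to L^p$ and $L^p\to L^2$ by negligible amounts. We apply Lemma~\ref{l:FS}, Proposition~\ref{p:restr}, \eqref{PP} and \eqref{vol}. Up to a negligible error, this gives
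\begin{equation}\label{count}
\|(\psi F)(\sL)\Pi_a\|_{p\to p}\lesssim\big(R^{d-1}\rho^{D+1}\big)^\sigma a^{D\sigma}(Ra)^{\frac12-\sigma}=R^{d\sigma+2\e(D+1)\sigma}(Ra)^{\frac12-2\sigma}.
\end{equation}
The last factor is at most $1$, because $Ra\ge1$ and $\sigma\ge\frac14$. There are $O(\log2R)$ values of $a$, and $\e$ is arbitrary. The theorem is proved.
\end{proof}

\section{Applications: proof of Theorems~\ref{t:BR} and~\ref{t:mult}}\label{s:app}

Given an even function $F$, a smooth dyadic partition of the support of $\widehat F$ yields
$$
F=\sum_RF_R,\qquad F_R\in\cB_R,\qquad\|F_R\|_2\lesssim R^{-s}\|F\|_{H^s}.
$$
We shall also use that, for a fixed even $\phi\in C_c^\infty(\R\setminus\{0\})$ and for $1\le p\le2\le q\le\infty$,
\begin{equation}\label{LP}
\Big\|\sum_{l\in\Z}\phi(2^{-l}\sL)g_l\Big\|_p\lesssim\big\|(\|g_l\|_p)_l\big\|_{\ell^p},\qquad
\big\|(\|\phi(2^{-l}\sL)f\|_q)_l\big\|_{\ell^q}\lesssim\|f\|_q .
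\end{equation}
These bounds are clear for the exponents $1$, $2$ and $\infty$, and the other cases follow by interpolation.

\subsection{Bochner--Riesz means}
Write $(1-\tau^2)_+^\delta=F^0(\tau)+F(\tau)$, where $F^0\in C_c^\infty(\R)$ is even and $F$ is supported in $\frac12\le|\tau|\le1$. The kernel of $F^0(\sL)$ is a Schwartz function. Hence $F^0(\sL)$ is bounded on $L^p$, and $\sup_t|F^0(\sL/t)f|$ is dominated by the Hardy--Littlewood maximal function of $f$.

The function $\widehat F(t)$ is a sum of the exponentials $e^{\pm it}$ multiplied by symbols of order $-\delta-1$. Therefore, for every $n$,
\begin{equation}\label{bump}
|F_R(\tau)|+R^{-1}|F_R'(\tau)|\lesssim R^{-\delta}\big(1+R\big||\tau|-1\big|\big)^{-n}.
\end{equation}
In particular $\|F_R\|_2\lesssim R^{-\delta-1/2}$. Since $F=\sum_R\psi F_R$, Theorem~\ref{t:key} shows that $S_1^\delta$ is bounded on $L^p$ when $\delta>d\sigma-\frac12$. By dilation, this proves the first estimate of Theorem~\ref{t:BR}. For $p=1$ it means that the kernel of $S_1^\delta$ is integrable, which gives the second estimate for $q=\infty$.

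For $q<\infty$ we pass through a square function, as in the Euclidean case \cite{Ch85}. Put
$$
w_t(\tau)\eqdefa\big(1+R\big||\tau|-t\big|\big)^{-1}.
$$

\begin{lemma}\label{l:sq}
Let $1<p\le p_*$ and $q=p'$. Let $(\Phi_t)_{1\le t\le2}$ be a continuous family in $\cB_R$ such that $|\Phi_t|\le w_t^2$. Then for every $\e>0$,
$$
\Big\|\Big(\int_1^2|(\psi\Phi_t)(\sL)f|^2dt\Big)^{\frac12}\Big\|_q\lesssim R^{d\sigma-1+\e}\|f\|_q .
$$
\end{lemma}

\begin{proof}
By duality, we must bound the operator
$$
(f_t)\longmapsto\int_1^2(\psi\overline{\Phi_t})(\sL)f_t\,dt
$$
from $L^p(G;L^2(1,2))$ to $L^p(G)$. We split it as in \eqref{split}. We have $\int_1^2w_t(\tau)^2dt\lesssim R^{-1}$ for all $\tau$, and $\|w_t\|_{R,2}\lesssim R^{-1/2}$. The Cauchy--Schwarz inequality in the spectral representation of $L$, followed by Proposition~\ref{p:restr}, gives
\begin{align*}
\Big\|\int_1^2(\psi\overline{\Phi_t})(\sL)\Pi_af_t\,dt\Big\|_2
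&\lesssim R^{-\frac12}\Big(\int_1^2\|(\psi w_t)(\sL)\Pi_af_t\|_2^2\,dt\Big)^{\frac12}\\
&\lesssim R^{-1}a^{D\sigma}(Ra)^{\frac12-\sigma}\Big(\int_1^2\|f_t\|_p^2\,dt\Big)^{\frac12}.
\end{align*}
Since $p\le2$, Minkowski's inequality bounds the last factor by the norm of $(f_t)$ in $L^p(G;L^2(1,2))$. The errors in the proof of Theorem~\ref{t:key} are negligible uniformly in $t$, because $\|\Phi_t\|_2\lesssim1$. Lemma~\ref{l:FS} then gives the bound \eqref{count} with an extra factor $R^{-1}$, and we sum over $a$ as before.
\end{proof}

For $1\le t\le2$ we have $F(\tau/t)=\sum_R\psi(\tau)F_R(\tau/t)$. The functions $F_R(\tau/t)$ and $R^{-1}\partial_t(F_R(\tau/t))$ of $\tau$ belong to $\cB_R$, and by \eqref{bump} they are bounded by $CR^{-\delta}w_t^2$. We combine Lemma~\ref{l:sq} with the elementary inequality
$$
\sup_{[1,2]}|\phi|^2\lesssim R\int_1^2\big(|\phi|^2+|R^{-1}\phi'|^2\big)\,dt .
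$$
For $\delta>d\sigma-\frac12$ and $\e$ small, we obtain
$$
\Big\|\sup_{1\le t\le2}|F(\sL/t)f|\Big\|_q\lesssim\sum_RR^{d\sigma-\frac12-\delta+\e}\|f\|_q\lesssim\|f\|_q .
$$
By dilation, the same holds on each interval $2^l\le t\le2^{l+1}$, and there we may replace $f$ by $\psi(2^{-l}\sL)f$. We bound the supremum over $l$ by the $\ell^q$ norm and use \eqref{LP}. This ends the proof of Theorem~\ref{t:BR}. \qed

\subsection{Spectral multipliers}
The passage from one scale to all scales follows a classical pattern, see \cite{Car,See}. The condition $s>d\sigma$ is open in $p$. By the Marcinkiewicz theorem, it is thus enough to prove a weak type $(p,p)$ bound for $1<p\le p_*$ and $s>d\sigma$.

Assume that the supremum in Theorem~\ref{t:mult} equals $1$. For $\tau>0$, write $F(\tau)=\sum_{l\in\Z}F^l(2^{-l}\tau)$, where $F^l$ is even, is supported in $\frac12\le|\tau|\le2$, and satisfies $\|F^l\|_{H^s}\lesssim1$. Fix $R$ and set
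$$
T_l=(\psi F^l_R)(2^{-l}\sL),\qquad T=\sum_lT_l,\qquad A=R^{d\sigma+\e-s}.
$$
We claim that $T$ is of weak type $(p,p)$ with constant $\lesssim A\log2R$. For small $\e$ these constants are summable in $R$. As $L^{p,\infty}$ is normable, the claim implies the theorem. In proving it we may assume that the sum over $l$ is finite.

By Theorem~\ref{t:key}, $\|T_l\|_{p\to p}\lesssim A$. Also $\|T\|_{2\to2}\lesssim R^{1/2-s}\le A$, since $d\sigma\ge\frac34$. Fix an even $\phi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on the support of $\psi$. The kernel $K$ of $(\psi F^l_R)(\sL)$ satisfies $K=k_\phi\star K$. By \eqref{moment}, there is a constant $C_0$ such that
\begin{equation}\label{CZ}
\int(1+|z|)|K(z)|\,dz\lesssim R^{C_0},\qquad\int|K(w^{-1}z)-K(z)|\,dz\lesssim R^{C_0}|w| .
\end{equation}

Let $f\in L^p$ and $\alpha>0$. Take a Calder\'on--Zygmund decomposition $f=g+\sum b_\nu$ with the following properties. Each $b_\nu$ has mean zero and is supported in a ball $B_\nu$ of radius $2^{-n_\nu}$, with $n_\nu\in\Z$. The supports have bounded overlap, and
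$$
\|g\|_2^2\lesssim\alpha^{2-p}\|f\|_p^p,\qquad\|b_\nu\|_p^p\lesssim\alpha^p|B_\nu|,\qquad\sum|B_\nu|\lesssim\alpha^{-p}\|f\|_p^p .
$$
By \eqref{CZ} and scaling,
$$
\|T_lb_\nu\|_{L^1(G\setminus2B_\nu)}\lesssim R^{C_0}2^{-|l-n_\nu|}\|b_\nu\|_1 .
$$
If $C_1$ is large enough, the terms $T_lb_\nu$ with $|l-n_\nu|>C_1\log2R$ therefore have total $L^1$ norm $\lesssim A\alpha\sum|B_\nu|$ outside $\bigcup2B_\nu$.

For the other terms, let $b^{(n)}$ be the sum of the $b_\nu$ with $n_\nu=n$. Since $T_l=\phi(2^{-l}\sL)T_l$, the first bound in \eqref{LP} gives, for each $j\in\Z$,
$$
\Big\|\sum_lT_lb^{(l+j)}\Big\|_p\lesssim A\Big(\sum_n\|b^{(n)}\|_p^p\Big)^{\frac1p}\lesssim A\|f\|_p .
$$
Only $O(\log2R)$ values of $j$ occur. Finally $\|Tg\|_2\lesssim A\|g\|_2$. Chebyshev's inequality, applied to the three contributions, shows that
$$
\big|\{|Tf|>A\alpha\log2R\}\big|\lesssim\alpha^{-p}\|f\|_p^p .
$$
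This proves the claim, and Theorem~\ref{t:mult}. \qed

\section{Optimality: proof of Theorem~\ref{t:nec}}\label{s:nec}

Assume that $S_1^\delta$ is bounded on $L^p$. We first derive a resolvent estimate, and then test it on an outgoing wave.

\smallskip
\emph{Step 1: a resolvent estimate.}
By dilation, $\|(s-h^2L)_+^\delta\|_{p\to p}\lesssim s^\delta$ for all $s,h>0$. Let $E=1+i\gamma$ with $0<\gamma\le1$. For $\lambda\ge0$ we have
$$
\frac1{\lambda-E}=(\delta+1)\int_0^\infty(s-\lambda)_+^\delta(s-E)^{-\delta-2}\,ds .
$$
Consequently, for all $u\in\mathcal S(G)$,
\begin{equation}\label{res}
\|u\|_p\lesssim\gamma^{-\delta-1}\|(h^2L-E)u\|_p .
\end{equation}
We fix $0<\e<1$, take $\gamma=h^{1-\e}$, and let $h\to0$.

\smallskip
\emph{Step 2: the test function.}
Let $U\subset\R^{d-1}$ be a closed ball centered at $0$, so small that $|P_\xi(x)|\le\frac12$ for $\xi\in U$ and $0\le x\le1$. Put
$$
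\varphi(x,\xi)=\int_0^x\sqrt{E-|P_\xi(s)|^2}\,ds,\qquad\varphi_0(x,\xi)=\int_0^x\sqrt{1-|P_\xi(s)|^2}\,ds,
$$
with the principal square root. There are no turning points, so the usual WKB recursion applies. It gives amplitudes $A_l$, smooth in $(x,\xi,\gamma)\in[0,1]\times U\times[0,1]$, with $A_0=(E-|P_\xi|^2)^{-1/4}$, such that
$$
w\eqdefa e^{i\varphi/h}\sum_{l=0}^{d}h^lA_l\quad\text{satisfies}\quad(-h^2\partial_x^2+|P_\xi|^2-E)w=-h^{d+2}e^{i\varphi/h}\partial_x^2A_d .
$$
We have $\operatorname{Im}\varphi\gtrsim\gamma x$, and $\varphi-\varphi_0=O(\gamma x)$ together with all its derivatives in $\xi$. Hence $e^{i(\varphi-\varphi_0)/h}$ and all its derivatives in $\xi$ are $O(e^{-c\gamma x/h})$.

Let $\beta$ be a nonzero smooth function supported in the interior of $U$. Let $\kappa$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$
u(x,y)=\kappa(x/h)\,\big(1-\kappa(2x-1)\big)\int e^{iy\cdot\xi/h}\,w(x,\xi)\,\beta(\xi)\,d\xi .
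$$
This is a Schwartz function supported in $0\le x\le1$. The function $(h^2L-E)u$ consists of three terms.

The first one comes from the derivatives of $\kappa(x/h)$ and is supported in $0\le x\le h$. There $\varphi/h$ is bounded together with its derivatives in $\xi$, so this term is $O((1+|y|/h)^{-d})$. The second one comes from the other cutoff and is supported in $\frac12\le x\le1$, where $e^{-c\gamma x/h}$ is smaller than any power of $h$. The third one is the WKB error. Integrating by parts in $\xi$ when $|y|$ is large, we see that the last two terms are $O(h^d(1+|y|)^{-d})$. Altogether,
\begin{equation}\label{source}
\|(h^2L-E)u\|_p\lesssim h^{d/p}.
\end{equation}

\smallskip
\emph{Step 3: a lower bound for $u$.}
Let $h^\e\le x\le2h^\e$. Then $\gamma x/h\le2$, so $|w|$ is comparable to $1$. By Plancherel's theorem,
$$
\|u(x,\cdot)\|_2^2\gtrsim h^{d-1}.
$$
Since $P_\xi$ is linear in $\xi$, the Hessian of $\varphi_0$ in $\xi$ satisfies
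$$
-\varphi_0''(\zeta,\zeta)\ge\int_0^x|P_\zeta(s)|^2ds\ge\mu|\zeta|^2,\qquad\mu\eqdefa c\,h^{(2k+1)\e}.
$$
Fix $y$, put $\Psi(\xi)=y\cdot\xi+\varphi_0(x,\xi)$, and let $\xi_0$ minimize $|\nabla\Psi|$ on $U$. By concavity,
$$
|\nabla\Psi(\xi)|\ge\tfrac12|\nabla\Psi(\xi)-\nabla\Psi(\xi_0)|\ge\tfrac12\mu|\xi-\xi_0|\qquad\text{on }U .
$$
The derivatives of $\Psi$ of order at least two are uniformly bounded. We estimate the integral defining $u$ trivially for $|\xi-\xi_0|\lesssim h^{1/2}$, and integrate by parts $d$ times elsewhere. This yields
$$
\|u(x,\cdot)\|_\infty\lesssim\mu^{-2d}h^{(d-1)/2}.
$$
We now use $\|u(x,\cdot)\|_2^2\le\|u(x,\cdot)\|_p^p\,\|u(x,\cdot)\|_\infty^{2-p}$ and integrate over $h^\e\le x\le2h^\e$. We obtain
$$
\|u\|_p\gtrsim h^{\frac{d-1}2+C\e},
$$
with $C$ independent of $\e$.

Together with \eqref{res}, \eqref{source} and $\gamma\ge h$, this gives $h^{(d-1)/2+C\e}\lesssim h^{d/p-\delta-1}$ as $h\to0$. Since $\e$ is arbitrary,
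$$
\delta\ge\frac dp-\frac{d+1}2=d\sigma-\frac12 .
$$
Theorem~\ref{t:nec} is proved. \qed

\begin{thebibliography}{99}

\bibitem{BBGL} H.~Bahouri, D.~Barilari, I.~Gallagher and M.~L\'eautaud, Spectral summability for the quartic oscillator with applications to the Engel group, arXiv:2206.10396.

\bibitem{Car} A.~Carbery, Variants of the Calder\'on--Zygmund theory for $L^p$-spaces, \emph{Rev. Mat. Iberoamericana} 2 (1986).

\bibitem{CO} P.~Chen and E.~M.~Ouhabaz, Weighted restriction type estimates for Grushin operators and application to spectral multipliers and Bochner--Riesz summability, \emph{Math. Z.} 282 (2016).

\bibitem{Ch85} M.~Christ, On almost everywhere convergence of Bochner--Riesz means in higher dimensions, \emph{Proc. Amer. Math. Soc.} 95 (1985).

\bibitem{Ch91} M.~Christ, $L^p$ bounds for spectral multipliers on nilpotent groups, \emph{Trans. Amer. Math. Soc.} 328 (1991).

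\bibitem{CS} M.~Cowling and A.~Sikora, A spectral multiplier theorem for a sublaplacian on $SU(2)$, \emph{Math. Z.} 238 (2001).

\bibitem{Fef} C.~Fefferman, A note on spherical summation multipliers, \emph{Israel J. Math.} 15 (1973).

\bibitem{FS} G.~B.~Folland and E.~M.~Stein, \emph{Hardy spaces on homogeneous groups}, Princeton University Press, 1982.

\bibitem{HY} Z.~Han and Z.~Yang, A sharp spectral multiplier theorem on the Engel group, arXiv:2610.08976.

\bibitem{Heb} W.~Hebisch, Multiplier theorem on generalized Heisenberg groups, \emph{Colloq. Math.} 65 (1993).

\bibitem{Hul} A.~Hulanicki, A functional calculus for Rockland operators on nilpotent Lie groups, \emph{Studia Math.} 78 (1984).

\bibitem{KR} H.~Koch and F.~Ricci, Spectral projections for the twisted Laplacian, \emph{Studia Math.} 180 (2007); arXiv:math/0412236.

\bibitem{KT} H.~Koch and D.~Tataru, Dispersive estimates for principally normal pseudodifferential operators, \emph{Comm. Pure Appl. Math.} 58 (2005); arXiv:math/0401234.

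\bibitem{MMN} A.~Martini, D.~M\"uller and S.~Nicolussi Golo, Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type, \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem{MM} G.~Mauceri and S.~Meda, Vector-valued multipliers on stratified groups, \emph{Rev. Mat. Iberoamericana} 6 (1990).

\bibitem{Mel} R.~Melrose, Propagation for the wave group of a positive subelliptic second-order differential operator, in \emph{Hyperbolic equations and related topics}, Academic Press, 1986.

\bibitem{Mu} D.~M\"uller, A restriction theorem for the Heisenberg group, \emph{Ann. of Math.} 131 (1990).

\bibitem{MNSS} D.~M\"uller, L.~Niedorf, A.~Seeger and B.~Stovall, Bochner--Riesz means on the Heisenberg group, arXiv:2607.02189.

\bibitem{MS} D.~M\"uller and E.~M.~Stein, On spectral multipliers for Heisenberg and related groups, \emph{J. Math. Pures Appl.} 73 (1994).

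\bibitem{N1} L.~Niedorf, An $L^p$-spectral multiplier theorem with sharp $p$-specific regularity bound on Heisenberg type groups, arXiv:2203.01307.

\bibitem{N3} L.~Niedorf, Spectral multipliers on M\'etivier groups, arXiv:2412.07920.

\bibitem{N4} L.~Niedorf, Spectral multipliers on two-step stratified Lie groups with degenerate group structure, arXiv:2501.16262.

\bibitem{See} A.~Seeger, Some inequalities for singular convolution operators in $L^p$-spaces, \emph{Trans. Amer. Math. Soc.} 308 (1988).

\bibitem{Tom} P.~A.~Tomas, A restriction theorem for the Fourier transform, \emph{Bull. Amer. Math. Soc.} 81 (1975).

\bibitem{Thr} \emph{Sharp spectral multiplier thresholds on two-step stratified Lie groups}, preprint, arXiv:2612.37612.

\end{thebibliography}
\end{document}
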